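\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\ve}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\sech}{\operatorname{sech}}
\DeclareMathOperator*{\Res}{Res}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Gaussian semiclassical limit]{Gaussian semiclassical limit of the focusing nonlinear Schr\"odinger equation with random data}
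\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The semiclassical limit of the focusing cubic Schr\"odinger equation on the line is determined at each point of space-time, for slowly varying data with an arbitrarily small Gaussian component of finite smoothness. At every nonzero time the solution converges in law to the initial amplitude multiplied by an independent standard complex Gaussian. The proof combines the concentration of the Zakharov-Shabat spectrum on the coordinate axes with Gaussian integration by parts along symmetries of the equation.
\end{abstract}

\maketitle

\section{Introduction}

We study the limit $h\to0$ of the Cauchy problem
\begin{equation}\label{nls}
ih\partial_t\psi+\frac{h^2}{2}\partial_x^2\psi+|\psi|^2\psi=0,\qquad \psi(x,0)=\psi_0(x),\quad x\in\R.
\end{equation}
It is integrated \cite{ZS} by means of the non-selfadjoint Zakharov-Shabat system
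\begin{equation}\label{zs}
h\partial_xu=Uu,\qquad U=-i\lambda\sigma_3+Q,\qquad
Q=\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix},
\end{equation}
where $\sigma_3=\operatorname{diag}(1,-1)$. The formal limit of \eqref{nls} is an elliptic system, and perturbations of wavelength $h$ grow at a rate of order $1/h$. Outside the analytic class the formal limit therefore predicts nothing. Our purpose is to find what takes its place for typical data.

Let $V$ be a smooth complex valued function with $V^{(k)}(x)=O(e^{-|x|})$ for every $k$. Let $s\ge4$ be an integer, and let $\xi$ be a complex white noise on $\R$. We take
\begin{equation}\label{data}
\psi_0=V+\ve\, w\,(1+\partial_x)^{-s}\xi,\qquad w(x)=\sech x .
\end{equation}
The perturbation is thus a stationary Gaussian process of class $C^{s-1}$, with spectral density proportional to $(1+k^2)^{-s}$, under a fixed envelope. Its amplitude $\ve>0$ may be fixed or may depend on $h$. We only assume that it is bounded and that $\ve\ge h^{1/20}$. Almost surely $\psi_0$ belongs to the Hilbert space $\HH$ with norm $\|q\|_\HH=2\|\cosh(x/2)q\|_{H^2}$.

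The energy of \eqref{nls} is indefinite, and conservation of mass and energy only gives $|\psi|=O(1/h)$. The first and simpler of our results shows that typical solutions are far smaller.

\begin{theorem}\label{thm:A}
For all $M,k>0$ there is a constant $C$ such that, for small $h$,
\[
\mathbb P\Big(\|\psi_0\|_\HH\le M\ \text{ and }\sup_{|x|,|t|\le M}|\psi(x,t)|>C\log(1/h)\Big)\le h^k .
\]
\end{theorem}

The main result identifies the limit. Let $\mathcal N$ be a complex random variable with density $\pi^{-1}e^{-|z|^2}$, independent of $\xi$.

\begin{theorem}\label{thm:B}
Let $x\in\R$ and $t\ne0$. For every bounded continuous function $f$ on $\C\times\HH$,
\begin{equation}\label{law}
\E f\big(\psi(x,t),\psi_0\big)-\E f\big(|\psi_0(x)|\,\mathcal N,\psi_0\big)\longrightarrow0,\qquad h\to0.
\end{equation}
For every $n\ge1$ and every bounded continuous $\zeta$ on $\HH$ with bounded support,
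\begin{equation}\label{moments}
\E\Big[\zeta(\psi_0)\big(|\psi(x,t)|^{2n}-n!\,|\psi_0(x)|^{2n}\big)\Big]\longrightarrow0.
\end{equation}
In particular:
\begin{itemize}
\item[(i)] if $\ve\to0$, so that $\psi_0\to V$, then $\psi(x,t)\to|V(x)|\,\mathcal N$ in law;
\item[(ii)] if $V=0$ and $\ve$ is fixed, then the law of $|\psi(x,t)|^2/\E|\psi_0(x)|^2$ converges to $2K_0(2\sqrt I)\,dI$, where $K_0$ is the modified Bessel function.
\end{itemize}
\end{theorem}

There is no average over $x$ or $t$ in this statement, and $t$ need not be large or small. Nothing is assumed about the number or the order of the turning points. By (i), the solution remains random when the randomness is removed from the data, for instance when $V=\sech x$. The density in (ii) is that of a product of two independent exponential variables.

Our starting point is the paper of Fujii\'e and Wittsten \cite{FW}. For real analytic periodic potentials they showed that the spectrum of \eqref{zs} concentrates on the real and imaginary axes, and they found the quantization conditions there. The corresponding results on the line are surveyed by Fujii\'e, Hatzizisis and Kamvissis \cite{FHK}. This spectral theory is motivated by the limit of \eqref{nls}, which has been described for analytic data and short times by G\'erard \cite{Ge}, for soliton ensembles by Kamvissis, McLaughlin and Miller \cite{KMM}, for special analytic scattering data by Tovbis, Venakides and Zhou \cite{TVZ} and Bertola and Tovbis \cite{BT}, and for a square barrier by Jenkins and McLaughlin \cite{JM}. In those works the solution is built from modulated waves with finitely many phases. Clarke and Miller \cite{CM} observed numerically how sensitive this picture is to the analyticity of the data. To our knowledge no limit was known for typical data of finite smoothness on any interval of time.

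The law in Theorem \ref{thm:B} was predicted in the physics of integrable turbulence. Agafontsev and Zakharov \cite{AZ} found Gaussian one-point statistics in long simulations of a noisy plane wave, and Gelash et al.\ \cite{Gel} reproduced them with random multi-solitons. Agafontsev, Randoux and Suret \cite{ARS} found the density in (ii) numerically for partially coherent waves, and explained it by assuming local Gaussianity. The factor $2$ in \eqref{moments} for $n=2$ was obtained from soliton gas theory in \cite{CERTRS}. Recently Congy and El \cite{CE} derived the mixture of exponential laws and the factor $n!$ for the long-time state of slowly varying ergodic data, starting from a soliton gas resolution conjecture and the numerical law of \cite{Gel}. Theorem \ref{thm:B} proves these formulas for the data \eqref{data}, in the semiclassical limit at a fixed time. The rigorous theory of random multi-solitons in \cite{GGMN} concerns a different regime, with a deterministic limit.

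We do not solve an inverse scattering problem. Instead we differentiate the solution along two families of symmetries and integrate by parts with respect to $\xi$. The first family consists of the commuting flows generated by the diagonal of the resolvent, as in \cite{FT,KV}. It yields a polynomial bound for the resolvent at time $t$, in the spirit of a Wegner estimate. The odd flows of this family almost preserve the law of $\psi_0$, but the even ones do not. The second family consists of the master symmetries of Orlov and Schulman \cite{OS}, which move the spectrum. A displacement of size $h$ almost preserves the law of $\psi_0$, and by time $t$ it has been sheared into an even flow of size one, much as in the Mautner phenomenon of homogeneous dynamics. The law at time $t$ is therefore almost invariant under the whole hierarchy. Related Gaussian estimates occur in the study of quasi-invariant measures \cite{Tz}.

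Invariance is converted into moments by an algebraic identity, which equates a Legendre polynomial with a Jacobian determinant modulo total derivatives. The idea that averages over invariant tori reduce to determinants for cohomological reasons is due to Babelon, Bernard and Smirnov \cite{BBS} and Nakayashiki and Smirnov \cite{NS}; see also \cite{DBDM} for the defocusing equation. Our identity follows from the theorem of Garland and Lepowsky \cite{GL} and is close to Kumar's description of Schubert classes \cite{Ku}. The joint law at distinct points, the circle, data with a fast phase, and the case $\ve=0$ are not treated here.

Section \ref{sec:prel} collects deterministic estimates and the symmetries. Theorem \ref{thm:A} is proved in Section \ref{sec:A} and Theorem \ref{thm:B} in Section \ref{sec:B}. The divergence estimate and the algebraic identity used there are established in Section \ref{sec:structure}.

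\section{Preliminaries}\label{sec:prel}

Fix $M\ge1$, and put $K=2M$ and $L=\log(1/h)$. Let $\BB$ and $\BB'$ be the open balls in $\HH$ of radii $M$ and $M/2$. Data in $\BB$ satisfy $|\psi_0|,|\partial\psi_0|\le M$ and $|\psi_0(y)|\le Ce^{-|y|/2}$. Unless otherwise stated, $\psi_0\in\BB$, $h$ is small, $(x,t)$ lies in a fixed compact set, and constants are uniform in these quantities.

The running space variable is $y$, and $\partial=\partial_y$. A prime denotes $\partial_\lambda$. On quantities that depend on $\lambda$, a subscript $t$ or $0$ means evaluation at $(x,t)$ or $(x,0)$. We fix $\chi\in C_0^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and write
\[
\langle A_1,A_2\rangle=\tfrac12\tr A_1A_2,\qquad \Omega_k=\{\lambda\in\C:|\im\lambda^2|\ge kMh\}.
\]

\subsection{Jost solutions}

The facts in this subsection are standard; see \cite{Caz,FT}. Equation \eqref{nls} defines a smooth global flow on $H^{2,2}=\{q\in H^2:y^2q\in L^2\}$, whose derivative is bounded on bounded sets for fixed $h$ and $t$. It is the compatibility condition of \eqref{zs} with
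$h\partial_tu=(\lambda U+\frac i2\sigma_3(|\psi|^2+h\partial Q))u$.
The transfer matrix $T(\lambda)$ from $(x,0)$ to $(x,t)$ is entire, and $T(\bar\lambda)^*=T(\lambda)^{-1}$.

Put $\theta=\lambda y+\lambda^2t$. For $\im\lambda\ge0$ let $u_\mp=e^{\mp i\theta/h}\phi_\mp$ be the simultaneous solutions with $\phi_-\to e_1$ as $y\to-\infty$ and $\phi_+\to e_2$ as $y\to+\infty$. Their Wronskian $a(\lambda)=\det(\phi_-,\phi_+)$ is independent of $(y,t)$. Where $a\ne0$ we set
\[
\Phi=(\phi_-,\phi_+/a),\qquad \Psi=\Phi e^{-i\theta\sigma_3/h},
\]
and we extend both to $\im\lambda<0$ by $\Phi(\lambda)=(\Phi(\bar\lambda)^*)^{-1}$. Define
\begin{equation}\label{defs}
R=\Psi\sigma_3\Psi^{-1},\quad A=\Psi'\Psi^{-1},\quad c=\langle A,R\rangle,\quad g(\lambda)=c_t(\lambda)-c_0(\lambda)+2i\lambda t/h .
\end{equation}
Then $R^2=\id$, $R(\bar\lambda)=R(\lambda)^*$, $g(\bar\lambda)=-\overline{g(\lambda)}$, and
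\begin{equation}\label{ode}
h\partial R=[U,R],\qquad A=\tfrac12R'R+cR,\qquad h\partial c=-iR_{11}.
\end{equation}
In the upper half plane $g=\hat c_t-\hat c_0$, where $\hat c=\det(\phi_-',\phi_+)/a$. Since $h\partial|\phi_-|^2=-4\im\lambda\,|\phi_{-,2}|^2$, and similarly for $\phi_+$, we have there
\begin{equation}\label{basic}
|a|\le|\phi_-||\phi_+|,\qquad|\phi_\pm|\le1,\qquad \tfrac12\|R\|\le|\phi_-||\phi_+|/|a|\le\|R\|.
\end{equation}
On the real axis $|\phi_\pm|=1$, and the jump of $R$ has norm $2(|a|^{-2}-1)^{1/2}$. As $|\lambda|\to\infty$ for fixed $h$, we have $\Phi\to\id$ and $\Phi'=O(1)$, and the variation of $\Phi$ along any direction in $H^{2,2}$ tends to zero, all uniformly in $\arg\lambda$. Moreover $\lambda(R-\sigma_3)\to iQ$ along the imaginary axis.

\subsection{Estimates at time zero}

The first lemma is a quantitative form of the concentration of the spectrum on the axes; compare \cite{FW,BOT}.

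\begin{lemma}\label{lem:green}
Let $\psi_0\in L^1$ satisfy $|\psi_0|,|\partial\psi_0|\le M$, and let $\lambda\in\Omega_2$. Put $d=|\im\lambda^2|$ and $\Lambda=|\lambda|+M$. Then $\lambda$ is not an eigenvalue, and the kernel $h^{-1}G(y,z)$ of $(h\partial-U)^{-1}$ at time zero satisfies
\[
\|G(y,z)\|\le(4\Lambda^2/d)^{3/2}e^{-d|y-z|/(4\Lambda h)}.
\]
\end{lemma}

\begin{proof}
We may assume $\im\lambda>0$. Solutions of \eqref{zs} satisfy $h^2\partial^2u=(-\lambda^2-|\psi_0|^2+h\partial Q)u$. Hence $j(u)=\im(u^*Uu)$ is monotone in $y$, with $|h\partial j|\ge d|u|^2/2$. Also $|j|\le\Lambda|u|^2$. Let $I(y)=\int_{-\infty}^y|u_-|^2$. Since $|h\partial|u|^2|\le2\Lambda|u|^2$, we obtain
\[
\frac h{2\Lambda}|u_-|^2\le I\le\frac{2h}d|j(u_-)|\le\frac{2h\Lambda}d|u_-|^2=\frac{2h\Lambda}d\partial I .
\]
Thus $|u_-(z)|^2\le4\Lambda^2d^{-1}e^{-d(y-z)/(2\Lambda h)}|u_-(y)|^2$ for $z\le y$, and $|j(u_-)|\ge d|u_-|^2/(4\Lambda)$. The last bound also holds for $u_+$, and $j(u_+)$ has the opposite sign. The values of $j$ on two unit vectors differ by at most $2\Lambda$ times the modulus of their determinant, so $|a|\ge d|u_-||u_+|/(4\Lambda^2)$. Finally, $\|G(y,z)\|=\|G(z,y)\|=|u_-(z)||u_+(y)|/|a|$ for $z<y$.
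\end{proof}

We identify a variation of $\psi_0$ with the corresponding variation $q$ of $Q$, and we denote derivatives with respect to $\psi_0$ by $D$. At time zero, for $\pm\im\lambda>0$, we have $R(y)=\mp(G(y+0,y)+G(y-0,y))$. The resolvent identity gives
\begin{equation}\label{DR}
DR(y)[q]=\mp\frac2h\int G(y,z)q(z)G(z,y)\,dz,\qquad R-\sigma_3=\int_0^1DR|_{\tau\psi_0}[\psi_0]\,d\tau .
\end{equation}
Higher derivatives are sums of longer products of the same kind.

Let $p=(\lambda^2+|\psi_0|^2)^{1/2}$ be the root lying in the same quadrant as $\lambda$, and set
\[
\alpha_*(\lambda)=\frac1h\int\im(p-\lambda)\,dy,\qquad d_0=h^{4/7},\qquad B=d_0/h=h^{-3/7}.
\]

\begin{lemma}\label{lem:wkb}
Let $\im\lambda\ge0$.
\begin{itemize}
\item[(i)] Outside any fixed neighborhood of $i[0,M]$ we have $\log|a|=\alpha_*+O(1)$ and $R_0=iU/p+O(h)$, and $1-|a|^2=O(h^2\lambda^{-4})$ if $\lambda$ is real.
\item[(ii)] If $d_0\le|\im\lambda^2|\le3d_0$, then $\log|a|=\alpha_*+O(B)$.
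\item[(iii)] If $\lambda\in\Omega_2$ or $|\lambda|\ge K$, then $-\log|a|\le CL(1+\im\lambda/h)$. If $|\lambda|\ge1/h$, then $-\log|a|\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\lambda+p|\ge|\psi_0|$. The matrix $S=\id-i\sigma_3Q/(\lambda+p)$ satisfies $US=-ipS\sigma_3$ and $\det S=2p/(\lambda+p)$. The substitution $u=Sv$ gives $h\partial v=(-ip\sigma_3-hS_1)v$, where $S_1=S^{-1}\partial S$ satisfies
\begin{equation}\label{S1}
\|S_1\|\le\frac{C|\lambda+p||\partial\psi_0|}{|p|^2},\qquad
(S_1)_{11}=\frac12\partial\log\det S-\frac{\bar\psi_0\partial\psi_0-\psi_0\partial\bar\psi_0}{4p(\lambda+p)}.
\end{equation}

In case (i), $\|S_1\|_{W^{1,1}}\le C/|\lambda|$. Put $v=(\id+hS_2)\tilde v$, where $S_2$ is off-diagonal and $[-ip\sigma_3,S_2]$ is the off-diagonal part of $S_1$. The equation for $\partial\tilde v$ is diagonal up to a term of $L^1$ norm $O(h|\lambda|^{-2})$. As $\im p\ge0$, Volterra iteration gives
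\[
\phi_-=\exp\Big(-\int_{-\infty}^y\big(\tfrac ih(p-\lambda)+(S_1)_{11}\big)\Big)\,S\big(e_1+O(h|\lambda|^{-2})\big),
\]
and the analogous formula for $\phi_+$. This proves (i), since $a=\phi_{-,1}(+\infty)$.

In (ii) we may now assume $|\lambda|\le K$. For $u=u_-$, the quotient $m=v_2/v_1$ vanishes at $-\infty$ and solves $h\partial m=2ipm+O(h\|S_1\|)(1+|m|^2)$. Since $|p|^2\ge d_0$ and $\im p\ge d_0/(2|p|)$, we have $h\|S_1\|/\im p\le Chd_0^{-3/2}=Ch^{1/7}$. Hence $m=O(h^{1/7})$ on $\R$. Integrating the equation for $\log v_1$ and using \eqref{S1}, we get $\log|a|-\alpha_*=O(d_0^{-1/2}+h^{1/7}/d_0)=O(B)$.

For $|\lambda|\ge K$, (iii) follows from (i), because $|\alpha_*|\le Ch^{-1}\min(\im\lambda,1/|\lambda|)$. For the remaining $\lambda$, note that $\int_{|y|>4L}|\psi_0|=O(h^2)$, so $|\phi_\mp(\mp4L)|\ge1/2$. Therefore $|\phi_\mp(0)|\ge\frac12e^{-8L\im\lambda/h}$, and we conclude by \eqref{basic} and Lemma \ref{lem:green}.
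\end{proof}

\subsection{Symmetries}

Every off-diagonal matrix function is a complex linear combination of two variations of $Q$. We differentiate along it by complex linearity. If a dot denotes such a derivative with respect to the initial datum and $\Xi=\dot\Psi\Psi^{-1}$, then
\begin{equation}\label{var}
\dot R=[\Xi,R],\qquad \dot c=\langle\Xi',R\rangle,\qquad \Xi_t=\dot TT^{-1}+T\Xi_0T^{-1}.
\end{equation}
Let $J=-i[\sigma_3,\cdot\,]$. For $\mu\in\Omega_2$ we introduce two vector fields on the space of data,
\[
X_\mu(y)=JR(y,0,\mu),\qquad Y_\mu(y)=JA(y,0,\mu).
\]
By \eqref{ode} and \eqref{DR} they decay exponentially and belong to $H^{2,2}$.

\begin{lemma}\label{lem:sym}
For $X_\mu$ and $Y_\mu$, respectively,
\[
\Xi_t(\lambda)=\frac{R_t(\lambda)-R_t(\mu)}{\lambda-\mu},\qquad
\Xi_t(\lambda)=\frac{A_t(\lambda)-A_t(\mu)}{\lambda-\mu}+\frac{2it}h\sigma_3 .
\]
In particular,
\begin{equation}\label{Xaction}
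X_\mu R(\lambda)=\frac{[R(\lambda),R(\mu)]}{\lambda-\mu},\qquad
X_\mu c(\lambda)=\omega(\lambda,\mu):=\frac{\langle R(\lambda),R(\mu)\rangle-1}{(\lambda-\mu)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let first $t=0$, and regard both sides as functions of $y$. By \eqref{ode} and $h\partial A=[U,A]-i\sigma_3$, both solve $h\partial\Xi=[U,\Xi]+\dot Q$. They are traceless, grow at most polynomially, and vanish at $-\infty$. A traceless solution of the homogeneous equation with polynomial growth is a constant multiple of $R(\lambda)$, so the two sides agree.

For general $t$, use $R_t=TR_0T^{-1}$ and $A_t=T'T^{-1}+TA_0T^{-1}$. They show that each right-hand side differs from $T\Xi_0T^{-1}$ by an entire function of $\lambda$. By \eqref{var}, so does $\Xi_t$. Both sides tend to zero as $|\lambda|\to\infty$, since $A=\Phi'\Phi^{-1}-i\theta'R/h$. Liouville's theorem shows that they are equal.
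\end{proof}

\subsection{Distant perturbations}

We shall have to cut these vector fields off in $y$. The next lemma bounds the resulting error.

\begin{lemma}\label{lem:far}
There is a constant $C_1$ such that, if $q\in H^{2,2}$ is supported in $|y|\ge C_1L$, the derivatives along $q$ satisfy
\[
\|\dot R_t(\lambda)\|+|\dot g(\lambda)|\le h^{-C}\|q\|_{W^{1,1}}\|R_t(\lambda)\|,\qquad\lambda\in\Omega_3,\ |\lambda|\le3/h.
\]
\end{lemma}

\begin{proof}
We may assume that $q$ is a real variation with $\|q\|_{W^{1,1}}=1$. Suppose that it is supported in $y\ge C_1L$. For $\im\lambda\ge0$, the solution $u_-$ does not vary at $(x,0)$. Thus $\Psi_0^{-1}\dot\Psi_0$ is strictly upper triangular, and variation of constants gives its entry
\[
\beta=-\frac1{ha^2}\int\big(q_{12}u_{+,2}^2-q_{21}u_{+,1}^2\big)\,dy .
\]
The matrix $F=T\Xi_0T^{-1}$ has norm $|\beta||u_-(x,t)|^2$. By \eqref{basic},
\[
\|F\|\le Ch^{-1}|a|^{-2}\exp\big(-2(C_1L-x-2t\re\lambda)\im\lambda/h\big).
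\]
If $C_1$ is large, Lemma \ref{lem:wkb}(iii) gives $\|F\|\le h^{-C}$ for $K\le|\lambda|\le3K$, and for $\lambda\in\Omega_2$ with $|\lambda|\le K$. For real $\lambda$ with $|\lambda|\ge K$, an integration by parts using \eqref{zs} gives $\|F\|\le C/(h|\lambda|)$. The same bounds hold in the lower half plane by conjugation.

Let $K\le r\le3K$. The function equal to $\dot TT^{-1}$ for $|\lambda|<r$ and to $\Xi_t$ for $|\lambda|>r$ is holomorphic off the circle and two real rays, and it vanishes at infinity. It is therefore the Cauchy integral of its jumps, and by \eqref{var} these are given by boundary values of $F$. Choosing $r$ away from $|\lambda|$, we obtain $\|\Xi_t\|\le h^{-C}$ for $\lambda\in\Omega_2$, $|\lambda|\le4/h$. This includes the case $t=0$. Cauchy's inequality and \eqref{var} now give the claim.

If $q$ is supported on the left, use $(u_-/a,u_+)$ in place of $\Psi$. This changes neither $R$ nor $g$.
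\end{proof}

\subsection{Integration by parts}\label{sub:ibp}

We regard $\xi$ as the standard Gaussian process on the real Hilbert space $\mathfrak H=L^2(\R,\C)$. The operator $\KK=w(1+\partial)^{-s}$ is Hilbert-Schmidt from $\mathfrak H$ to $\HH$. Let $\delta$ be the Skorokhod integral and $\|\cdot\|_{k,2}$ the Gaussian Sobolev norms. We use Meyer's inequality $\|\delta^k(\mathbf u)\|_{L^2}\le C\|\mathbf u\|_{k,2}$ for $\mathfrak H^{\otimes k}$-valued $\mathbf u$, $k=1,2$; see \cite[Chapter 1]{Nu}. If $Z$ is a vector field for which $\mathbf u=\ve^{-1}\KK^{-1}Z$ has finite $\|\cdot\|_{1,2}$ norm, we write $\operatorname{div}Z=\delta(\mathbf u)$. Then
\begin{equation}\label{ibp}
\E[ZF]=\E[F\operatorname{div}Z]
\end{equation}
for bounded $C^1$ functions $F$ on $\HH$ with bounded derivative. We also use that a linear map $\mathfrak H\to C(I)$ of norm $\beta$ has Hilbert-Schmidt norm at most $C|I|^{1/2}\beta$ as a map into $L^2(I)$.

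Put $\vartheta=0.49$. Let $\mathsf M\ge1$ be the least number such that the $C^{s-1+\vartheta}$ norm of $\psi_0/w$ on $[y,y+1]$ is at most $\mathsf M(1+|y|)$ for all $y$. By Fernique's theorem, all moments of $\mathsf M$ are bounded uniformly in $h$.

\section{The resolvent at nonzero times}\label{sec:A}

At time $t$ the potential oscillates on the scale $h$, and Lemma \ref{lem:green} no longer applies. In this section we recover a polynomial bound for
\[
\RR=\sup_{\lambda\in\Omega_4}\|R_t(\lambda)\|
\]
on average, and we deduce Theorem \ref{thm:A} from it.

\begin{lemma}\label{lem:logder}
If the disc $\Delta$ with center $\lambda$ and radius $r$ lies in $\Omega_2\cap\{|\lambda|\le4/h\}$, then
\[
|g(\lambda)|+\|\Phi_t'\Phi_t^{-1}(\lambda)\|\le h^{-C}r^{-1}\sup_\Delta\|R_t\|.
\]
\end{lemma}

\begin{proof}
We may assume $\im\lambda>0$. Let $\Phi_1,\Phi_2$ be the columns of $\Phi$. By \eqref{basic}, both $|\hat c|$ and $\|\Phi'\Phi^{-1}\|$ are at most $\|R\|\sum_j|\Phi_j'|/|\Phi_j|$. By Lemma \ref{lem:wkb}(iii), $|\log|\Phi_j||\le h^{-C}$ on $\Delta$. Choose an orthonormal basis in which the components $f_1,f_2$ of $\Phi_j$ have equal moduli at $\lambda$. By the Poisson-Jensen formula, the mean of $|f_k'/f_k|$ over the concentric disc of radius $r/4$ is at most $h^{-C}/r$. Now use $|\Phi_j'|/|\Phi_j|\le\sum_k|f_k'/f_k|$ and the mean value property of $\hat c$ and $\Phi'\Phi^{-1}$. For $\hat c_0$, recall that $\|R_0\|\le h^{-C}$ by Lemma \ref{lem:green}.
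\end{proof}

\begin{proposition}\label{prop:wegner}
$\E[1_{\BB'}\RR^2]\le h^{-C}$.
\end{proposition}

\begin{proof}
Let $\zeta\ge0$ be a smooth function of $\|\psi_0\|_\HH^2$, supported in $\BB$ and equal to $1$ on $\BB'$. Let $\mathcal D$ be the interior of $\Omega_3\cap\{|\mu|\le3/h\}$. For $\mu\in\mathcal D$, \eqref{Xaction} gives
\begin{equation}\label{positive}
-8(\im\mu)^2X_\mu g(\bar\mu)=\tr R_t(\mu)^*R_t(\mu)-\tr R_0(\mu)^*R_0(\mu).
\end{equation}
The right-hand side is quadratic in $R_t$, whereas Lemma \ref{lem:logder} bounds $g$ linearly.

Put $\chi_1(y)=\chi(y/C_1L)$. By Lemma \ref{lem:green}, \eqref{DR} and \eqref{ode}, $\|X_\mu\|_{W^{1,1}}\le h^{-C}$. By Lemma \ref{lem:far}, the field $(1-\chi_1)X_\mu$ therefore contributes at most $h^{-C}\|R_t(\mu)\|$ to \eqref{positive}.

On the support of $\chi_1$ we have $1/w\le h^{-C}$. At time zero $\|R\|\le h^{-C}$ and $\|DR[\KK f]\|\le h^{-C}\|f\|_{\mathfrak H}$. Differentiating $h\partial R=[U,R]$ repeatedly, we get the same bounds there for the first $s$ derivatives in $y$, with an additional factor $\mathsf M^C$. Hence $\|\operatorname{div}(\zeta\chi_1X_\mu)\|_{L^2}\le h^{-C}$. We apply \eqref{ibp} to $F=\zeta g(\bar\mu)$. With $m(\mu)=\E[\zeta^2\|R_t(\mu)\|^2]$, the result is
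\[
m(\mu)\le h^{-C}\big(1+m(\mu)^{1/2}+\E[\zeta^2|g(\mu)|^2]^{1/2}\big).
\]

Let $r(\mu)=\min(1,\operatorname{dist}(\mu,\C\setminus\mathcal D))$ and $m_*=\sup_{\mathcal D}r^4m$. This is finite by \eqref{basic} and Lemma \ref{lem:wkb}(iii). Lemma \ref{lem:logder} with radius $r/4$, together with the subharmonicity of $\|R_t\|^2$, gives $\E[\zeta^2|g|^2]\le h^{-C}r^{-6}m_*$. Thus $m_*\le h^{-C}(1+m_*^{1/2})$, and $m_*\le h^{-C}$.

On $\Omega_4\cap\{|\mu|\le1/h\}$ we have $r\ge h^2/C$. Subharmonicity bounds the supremum of $\|R_t\|^2$ over this set by $h^{-C}\int_{\mathcal D}r^4\|R_t\|^2$. For $|\mu|\ge1/h$ we have $\|R_t\|\le2/|a|\le C$.
\end{proof}

For a large constant $N$, introduce the event
\[
\GG=\{\psi_0\in\BB',\ \RR\le h^{-N}\}.
\]
By Proposition \ref{prop:wegner}, with $C$ independent of $N$,
\begin{equation}\label{bad}
\mathbb P(\BB'\setminus\GG)\le\E[1_{\BB'\setminus\GG}\RR]\le h^{N-C}.
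\end{equation}
Constants in estimates on $\GG$ may depend on $N$.

\begin{lemma}\label{lem:good}
The following estimates hold on $\GG$, at time $t$ and at time zero.
\begin{itemize}
\item[(i)] $\|R\|\le3e^{CL/|\lambda|}$ for $|\lambda|\ge2K$.
\item[(ii)] For fixed $\nu_*>0$, $\|R\|\le3e^{CL|\im\lambda|}$ for $|\lambda\pm\nu_*|\le\nu_*/4$.
\item[(iii)] $|\psi|\le CL$, and $\lambda(R-\sigma_3)=iQ+O(L^2/|\lambda|+h)$ for $2|\im\lambda|\ge|\lambda|\ge2L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\im\lambda\ge0$. The function $\log\|R\|$ is subharmonic where $a\ne0$, and it is at most $CL$ on $\Omega_4$. Away from the origin, Lemma \ref{lem:wkb}(i) and \eqref{basic} bound it by $\log3$ on $\R$ and by $C$ within distance $O(h)$ of $\R$. The two-constants theorem in a half disc gives (ii).

In the variable $E=\lambda^2$, consider the half strip $\re E\le-K^2$, $|\im E|\le4Mh$. There $\log\|R\|\le C/h$, with the bound $CL$ on the long sides. Seen from $\re E\le-2K^2$, the short side has harmonic measure $O(e^{-1/(Ch)})$. Hence $\log\|R\|\le CL$ on the whole semicircle $|\lambda|=2K$, and the two-constants theorem in its exterior gives (i).

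Finally, for $|\lambda|>L$, write $R-\sigma_3$ as the Cauchy integral of $R$ over the circle of radius $L$, plus that of its jump over the two real rays. On the circle $R=O(1)$ by (i). The jump at a real point $\nu$ is $O(h\nu^{-2})$ by Lemma \ref{lem:wkb}(i). Letting $\lambda\to i\infty$, we find $iQ=\frac1{2\pi i}\oint R\,d\nu+O(h)=O(L)$. Expanding the Cauchy kernel gives the rest of (iii).
\end{proof}

\begin{proof}[End of Proof of Theorem \ref{thm:A}]
After enlarging $M$ we may assume $\psi_0\in\BB'$. Conservation of mass and energy gives $\|\psi\|_{H^1}+\|\partial_t\psi\|_{H^{-1}}\le h^{-C}$. Thus $\psi$ is H\"older continuous in $(x,t)$ with norm at most $h^{-C}$, and it is enough to bound it on a grid of $h^{-C}$ points. At each of them we apply Lemma \ref{lem:good}(iii) and \eqref{bad}, with $N$ sufficiently large.
\end{proof}

\section{The law of the solution at nonzero times}\label{sec:B}

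From now on $x$ and $t\ne0$ are fixed. Put $v=|\psi_0(x)|$ and $p(\lambda)=(\lambda^2+v^2)^{1/2}$. We use an auxiliary scale $\rho=e^{\sqrt L}$, which is larger than every power of $L$ and smaller than every positive power of $1/h$. The notation $F=\tO(\beta)$ means $|F|\le C\rho^C\beta$.

\subsection{The size of the Jost solutions}

The function $\log|\phi_-|$ is of order $1/h$. We need to know that it changes by less than $h^{-1/2}$ between times $0$ and $t$.

\begin{proposition}\label{prop:size}
On $\GG$, the function $\Gamma=\log|\phi_-(x,t,\lambda)|-\log|\phi_-(x,0,\lambda)|$ is $O(B)$ for $\im\lambda>0$, $|\im\lambda^2|\ge2d_0$.
\end{proposition}

\begin{proof}
We use the variable $E=\lambda^2$, with $\im\lambda\ge0$, and first compare the values at $E$ and $\bar E$. Let $f_\pm=\log|\phi_\pm|$, at either of the two times. Let $\alpha=\log|a|$ and $\kappa=4Mh$. The functions $f_\pm\le0$ are continuous on $\C$ and subharmonic off $[0,\infty)$. For $|\im E|\ge\kappa$, the function $\alpha$ is bounded and harmonic, and \eqref{basic} gives
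\begin{equation}\label{sum}
\alpha\le f_-+f_+\le\alpha+CL.
\end{equation}

For $k\in\{\kappa,2\kappa\}$ consider $f_\mp(\bar E+2ik)+f_\pm(E)-\alpha(E)$ in the half plane $\im E\ge k$. It is bounded above, and subharmonic off the ray $2ik+[0,\infty)$. It is at most $CL$ on the boundary by \eqref{sum}. On the ray it is at most $-\alpha\le CL(1+|E|^{-1/2})$, by Lemma \ref{lem:wkb}(iii). Comparison with a multiple of the harmonic function $1+\re(-iE)^{-1/2}$ and another use of \eqref{sum} give
\[
f_\pm(\bar E+2ik)\le f_\pm(E)+CL(1+|E|^{-1/2}),\qquad \im E\ge k.
\]
The mirror inequality holds for $\im E\le-k$.

Let $d_0\le\im E\le2d_0$ and $E_1=E+4i\kappa$. Reflection in the line $\im=2\kappa$ takes $E_1$ to $\bar E$. Successive reflections in $\im=\kappa$ and $\im=-\kappa$ take it to $E$. Hence
\begin{equation}\label{onesided}
f_\pm(E),\ f_\pm(\bar E)\le f_\pm(E_1)+CB.
\end{equation}
The function $\alpha_*$ is invariant under $E\mapsto\bar E$. Between $E$ and $E_1$ its gradient is at most $h^{-1}\int|p^{-1}-\lambda^{-1}|\,dy\le CLh^{-1}d_0^{-1/2}$. By Lemma \ref{lem:wkb}(ii), the values of $\alpha$ at $E$, $\bar E$ and $E_1$ thus agree up to $O(B)$. In view of \eqref{sum}, the inequalities \eqref{onesided} are then equalities up to $O(B)$. We conclude that
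\begin{equation}\label{oddpart}
\Gamma(E)-\Gamma(\bar E)=O(B),\qquad d_0\le|\im E|\le2d_0.
\end{equation}

To estimate $\Gamma(E)+\Gamma(\bar E)$ we use that $T$ is entire. Let $\pi_1,\pi_2$ be the coordinate projections. Then
\[
T=e^{-i\lambda^2t/h}T_1+e^{i\lambda^2t/h}T_2,\qquad T_j=\Phi_t\pi_j\Phi_0^{-1}.
\]
By \eqref{sum}, $\log\|T_1\|=\Gamma+O(L)$ and $\log\|T_2\|=-\Gamma+O(L)$ on $\Omega_4$. Also $T_j=O(1)$ for $|\lambda|\ge1/h$. Write $F^\star(\lambda)=\overline{F(-\bar\lambda)}$. We have $T\otimes T^\star=H+H_1$, where
\[
H=T_1\otimes T_1^\star+T_2\otimes T_2^\star,\qquad
H_1=e^{-2i\lambda^2t/h}T_1\otimes T_2^\star+e^{2i\lambda^2t/h}T_2\otimes T_1^\star .
\]
Put $\chi_2=\chi(\im\lambda^2/d_0)\chi(h|\lambda|)$ and $\widetilde H=T\otimes T^\star-(1-\chi_2)H_1$. This function is smooth and bounded in the upper half plane, and it is $O(1)$ on $\R$. By \eqref{oddpart}, $\bar\partial\widetilde H=H_1\bar\partial\chi_2=O(e^{CB})$, with support in $|\lambda|\le2/h$. We subtract the Cauchy transform of $\bar\partial\widetilde H$ and apply the maximum principle. It follows that $\widetilde H=O(e^{CB})$.

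On $|\im E|=2d_0$ we have $H=\widetilde H$, and the two terms of $H$ have norms $\exp(\pm(\Gamma(E)+\Gamma(\bar E))+O(L))$. Therefore $\Gamma(E)+\Gamma(\bar E)=O(B)$ there, and $\Gamma=O(B)$ by \eqref{oddpart}. The maximum principle for $T_1$ and $T_2$ extends this bound to $|\im E|\ge2d_0$.
\end{proof}

\subsection{Almost invariance}

Let $\lambda_1=(1+i)\rho$ and $\lambda_2=3\lambda_1$, and let $\Delta_j$ be the closed disc of radius $\rho/4$ about $\lambda_j$. Fix $\nu_*\in(0,1)$ and put $\nu_0=\nu_*+i/\rho$. We call $\nu$ \emph{admissible} if $\nu\in\Delta_1$ or $\nu=\nu_0$. For such $\nu$ we define
\begin{equation}\label{Z}
Z_\nu=\frac12(X_\nu+X_{-\nu})+\frac{ih}{4\nu t}(\widetilde Y_\nu+\widetilde Y_{-\nu}),\qquad
\widetilde Y_\nu=Y_\nu-c_0(\nu)X_\nu .
\end{equation}
This field hardly moves the datum, but at time $t$ it acts like $X_\nu$.

\begin{lemma}\label{lem:action}
On $\GG$ we have $\|R_t\|\le4$ and $g=\tO(B)$ on $\Delta_1\cup\Delta_2\cup\{\nu_0\}$. For admissible $\nu$ and $\lambda\in\Delta_1\cup\Delta_2\cup\{\bar\lambda_1\}$,
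\begin{equation}\label{ZR}
Z_\nu R_t(\lambda)=\frac{[R_t(\lambda),R_t(\nu)]}{\lambda-\nu}-\frac1\nu[\sigma_3,R_t(\lambda)]+\tO(hB).
\end{equation}
For $\nu\in\Delta_1$ and $\lambda\in\Delta_2$,
\begin{equation}\label{Zg}
Z_\nu g(\lambda)=\frac{\langle R_t(\lambda),R_t(\nu)\rangle}{(\lambda-\nu)^2}-\frac{p'(\lambda)p'(\nu)}{(p(\lambda)-p(\nu))^2}+\tO(hB).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the union of $\Delta_1\cup\Delta_2\cup\{\nu_0\}$ and its images under reflection in one or both axes. By Lemma \ref{lem:good}, $\|R_t\|,\|R_0\|\le4$ within distance $1/(2\rho)$ of $\Sigma$.

Let $\lambda_*$ lie in the upper half plane, within distance $1/(4\rho)$ of $\Sigma$. At either time put $\Pi=(\id+R)/2$ and $e=\phi_-(\lambda_*)/|\phi_-(\lambda_*)|$. In a disc of radius $1/(C\rho)$ about $\lambda_*$ we can write $\phi_-=f\,\Pi e$, where $f$ is holomorphic and $\log|f|=\log|\phi_-|+O(1)$. Since $\Pi\Pi'\Pi=0$, the vector $\Pi'(\lambda_*)e$ is proportional to $\phi_+(\lambda_*)$. Thus $\hat c=f'/f$ at $\lambda_*$. By Proposition \ref{prop:size}, the harmonic function $\log|f_t/f_0|$ is $O(B)$, so $g(\lambda_*)=\tO(B)$. Consequently, derivatives and difference quotients on $\Sigma$ are $\tO(1)$ for $R$ and $\tO(B)$ for $g$.

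By Lemma \ref{lem:sym} and \eqref{ode}, the field $\widetilde Y_\nu$ has
\begin{multline*}
\Xi_t(\lambda)=\frac{(R_t'R_t)(\lambda)-(R_t'R_t)(\nu)}{2(\lambda-\nu)}+\frac{c_t(\lambda)-c_t(\nu)}{\lambda-\nu}R_t(\lambda)\\
+\Big(g(\nu)-\frac{2i\nu t}h\Big)\frac{R_t(\lambda)-R_t(\nu)}{\lambda-\nu}+\frac{2it}h\sigma_3 .
\end{multline*}
At time zero the last two terms are absent. The second term does not act on $R$. Its contributions at the two times to the variation of $g(\lambda)$ add up to $\partial_\lambda\frac{g(\lambda)-g(\nu)}{\lambda-\nu}$. Hence
\begin{align*}
\widetilde Y_\nu R_t(\lambda)&=-\frac{2i\nu t}hX_\nu R_t(\lambda)+\frac{2it}h[\sigma_3,R_t(\lambda)]+\tO(B),\\
\widetilde Y_\nu g(\lambda)&=-\frac{2i\nu t}h\omega_t(\lambda,\nu)+\tO(B),
\end{align*}
and likewise for $-\nu$. Inserting this in \eqref{Z} gives \eqref{ZR} and
\[
Z_\nu g(\lambda)=\omega_t(\lambda,\nu)-\tfrac12\big(\omega_0(\lambda,\nu)+\omega_0(\lambda,-\nu)\big)+\tO(hB).
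\]
By Lemma \ref{lem:wkb}(i), $\langle R_0(\lambda),R_0(\pm\nu)\rangle=(\lambda\nu\pm v^2)/(p(\lambda)p(\nu))+O(h)$. Up to $O(h)$ we therefore have
\[
\frac{\omega_0(\lambda,\nu)+\omega_0(\lambda,-\nu)}2+\frac1{(\lambda-\nu)^2}
=\frac{\lambda\nu\,(p(\lambda)+p(\nu))^2}{p(\lambda)p(\nu)(\lambda^2-\nu^2)^2}
=\frac{p'(\lambda)p'(\nu)}{(p(\lambda)-p(\nu))^2},
\]
which proves \eqref{Zg}.
\end{proof}

A \emph{weight} is a smooth function $\zeta:\HH\to\C$, supported in $\BB'$, which is $\tO(1)$ together with each of its derivatives. The following estimate is proved in \S\ref{sub:div}.

\begin{theorem}\label{thm:div}
For every weight $\zeta$, uniformly for admissible $\nu$,
\[
\big\|\operatorname{div}\big(\zeta\chi(y/\rho)Z_\nu\big)\big\|_{L^2}=\tO(\ve^{-1}h^\vartheta).
\]
\end{theorem}

Set $\hat\psi=-i\lambda_1R_t(\lambda_1)_{12}$. By Lemma \ref{lem:good}(iii), $\hat\psi=\psi(x,t)+O(L^2/\rho)$ on $\GG$.

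\begin{proposition}\label{prop:inv}
Let $F$ be a polynomial of fixed degree, with coefficients $\tO(1)$, in finitely many Taylor coefficients of $R_t$ and $g$ at $\lambda_1$ and $\lambda_2$. Assume that it has degree at most one in those of $g$. Alternatively, let $F=f(\hat\psi)$ with $f\in C_0^\infty(\C)$. If $N$ is large enough, then
\[
\E[1_\GG\,\zeta\,Z_\nu F]=O(h^{1/100})
\]
for every weight $\zeta$, uniformly for admissible $\nu$.
\end{proposition}

\begin{proof}
Consider all Taylor coefficients of $R_t$ and $g$ at the two points, up to the highest order that occurs in $F$. On $\GG$ they are $\tO(1)$ and $\tO(B)$, respectively. Let $\Theta$ be a smooth cutoff in these coefficients, equal to $1$ near the values taken on $\GG$, on whose support bounds of the same form hold. Then $\Theta F=\tO(B)$ everywhere on $\BB$. For fixed $h$ its derivative is bounded on $\BB$, so \eqref{ibp} applies after multiplication by a cutoff equal to $1$ on $\BB'$.

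By Lemma \ref{lem:green} and \eqref{DR}, the field $(1-\chi(y/\rho))Z_\nu$ has $W^{1,1}$ norm at most $h^{-C}e^{-\rho/4}$. By Lemma \ref{lem:far}, its effect on $\Theta F$ is $O(h^\infty)\RR$. Theorem \ref{thm:div} therefore gives
\[
\E[\zeta Z_\nu(\Theta F)]=\tO(B\ve^{-1}h^\vartheta)=O(h^{1/100}),
\]
because $0.49-3/7-1/20>1/100$.

It remains to discard $\BB'\setminus\GG$. By Lemmas \ref{lem:sym} and \ref{lem:logder}, the Taylor coefficients of the matrix $\Xi_t$ of $Z_\nu$ at $\lambda_j$ and $\bar\lambda_j$ are bounded by $h^{-C}\RR$. By \eqref{var} and the choice of $\Theta$, we get $|Z_\nu(\Theta F)|\le h^{-C}\RR$ for small $h$, with $C$ independent of $N$. Now apply \eqref{bad}.
\end{proof}

\subsection{Computing the moments}\label{sub:moments}

In the coordinate $z=(\lambda-\lambda_1)/(\lambda-\lambda_2)$, write $R_t=\sum_{l\ge0}r_lz^l$ near $\lambda_1$ and $R_t=\sum_{l\ge0}\tilde r_lz^{-l}$ near $\lambda_2$. For $j,k\ge1$ put
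\[
\mathsf a_j=\sum_{l=1}^jr_{j-l}z^{-l},\qquad \mathsf b_k=\sum_{l=1}^k\tilde r_{k-l}z^l,\qquad
\gamma_{jk}=\sum_{l=1}^{\min(j,k)}l\,\langle r_{j-l},\tilde r_{k-l}\rangle .
\]
Since $\mathsf a_j$ is the principal part of $z^{-j}R_t$, the commutator $[\mathsf a_j,R_t]$ is regular at both points. The formula $\nabla_jR_t=[\mathsf a_j,R_t]$ thus defines a derivation on polynomials in the traceless matrices $r_l,\tilde r_l$. We call such a polynomial \emph{invariant} if it is unchanged by simultaneous conjugation. Let $P_n$ be the Legendre polynomial with $P_n(1)=1$. The next result is proved in \S\ref{sub:alg}.

\begin{theorem}\label{thm:alg}
We have $\nabla_j\gamma_{lk}=\nabla_l\gamma_{jk}$. For every $n\ge1$ there are invariant polynomials $F_1,\dots,F_n$ such that, whenever $\langle r_0,r_0\rangle=\langle\tilde r_0,\tilde r_0\rangle=1$,
\[
\det(\gamma_{jk})_{j,k\le n}=n!\,P_n(\langle r_0,\tilde r_0\rangle)+\sum_{j=1}^n\nabla_jF_j .
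\]
\end{theorem}

\begin{proposition}\label{prop:legendre}
Let
\[
\eta=\langle R_t(\lambda_1),R_t(\lambda_2)\rangle,\qquad
\varkappa=\frac{p'(\lambda_1)p'(\lambda_2)(\lambda_1-\lambda_2)^2}{(p(\lambda_1)-p(\lambda_2))^2}.
\]
For every $n$, every weight $\zeta$ and all large $N$,
\[
\E\big[1_\GG\,\zeta\,\big(P_n(\eta)-\varkappa^{n(n+1)/2}\big)\big]=\tO(h^{1/100}).
\]
\end{proposition}

\begin{proof}
Define
\[
Z^{(j)}=-\frac1{2\pi i}\oint_{\partial\Delta_1}z(\nu)^{-j}Z_\nu\,d\nu,\qquad g_k=\Res_{\lambda=\lambda_2}z(\lambda)^kg(\lambda).
\]
By \eqref{ZR}, on $\GG$ the field $Z^{(j)}$ acts on $R_t$ as $\nabla_j$ plus a commutator with a matrix independent of $\lambda$, up to $\tO(hB)$. This commutator annihilates invariant polynomials. The form $d\lambda\,d\nu/(\lambda-\nu)^2$ is M\"obius invariant, and its expansion in the coordinate $z$ shows that
\[
\gamma_{jk}=-\Res_{\lambda=\lambda_2}\Res_{\nu=\lambda_1}z(\nu)^{-j}z(\lambda)^k\frac{\langle R_t(\lambda),R_t(\nu)\rangle}{(\lambda-\nu)^2}.
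\]
Define $\gamma^0_{jk}$ by the same formula with the kernel $p'(\lambda)p'(\nu)/(p(\lambda)-p(\nu))^2$. Then \eqref{Zg} reads $Z^{(j)}g_k=\gamma_{jk}-\gamma^0_{jk}+\tO(hB)$. We accordingly extend $\nabla_j$ by
\[
\nabla_jg_k=\gamma_{jk}-\gamma_{jk}^0,\qquad\nabla_j\gamma^0_{lk}=0.
\]
If $F$ is an invariant polynomial of degree at most one in the $g_k$, then $Z^{(j)}F=\nabla_jF+\tO(hB^2)$ on $\GG$, and $hB^2=h^{1/7}$. Proposition \ref{prop:inv} gives
\begin{equation}\label{total}
\E[1_\GG\,\zeta\,\nabla_jF]=\tO(h^{1/100}).
\end{equation}
The coefficients of $F$ may also depend polynomially on the $\gamma^0_{jk}$, since these are smooth functions of $v^2$ that can be absorbed in the weight.

Consider the $n\times n$ matrices $\gamma$ and $\gamma^0$. Let $m_{jk}$ be the $(j,k)$ cofactor of the matrix whose first $k$ columns are those of $\gamma$ and whose remaining columns are those of $\gamma^0$. All these columns are curl free by Theorem \ref{thm:alg}, so Piola's identity gives $\sum_j\nabla_jm_{jk}=0$. Replacing one column at a time, we obtain
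\[
\det\gamma-\det\gamma^0=\sum_{j,k}m_{jk}\nabla_jg_k=\sum_{j,k}\nabla_j(m_{jk}g_k).
\]
By \eqref{total} and Theorem \ref{thm:alg}, it remains to show that $\det\gamma^0=n!\,\varkappa^{n(n+1)/2}$.

Put $\hat z=(p-p(\lambda_1))/(p-p(\lambda_2))$, and let $\beta_j$ be the value of $\hat z/z$ at $\lambda_j$. The form that defines $\gamma^0$ is
\[
\sum_{l\ge1}l\,\hat z(\nu)^{l-1}\hat z(\lambda)^{-l-1}\,d\hat z(\nu)\,d\hat z(\lambda).
\]
Hence $\gamma^0$ is the product of a lower triangular matrix with diagonal $(\beta_1^l)$, the matrix $\operatorname{diag}(l)$, and an upper triangular matrix with diagonal $(\beta_2^{-l})$. Since $\beta_1/\beta_2=\varkappa$, the formula follows.
\end{proof}

\begin{proof}[End of Proof of Theorem \ref{thm:B}]
Let $\zeta$ be a weight independent of $h$. Put $\epsilon_1=\frac12(\lambda_1^{-1}-\lambda_2^{-1})^2$, which is of exact order $\rho^{-2}$. We have $1-\eta=\frac12\langle r_0-\tilde r_0,r_0-\tilde r_0\rangle$. Lemma \ref{lem:good}(iii) and the expansion of $p$ therefore give, on $\GG$,
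\begin{equation}\label{expand}
1-\eta=\epsilon_1\big(|\psi(x,t)|^2+O(L^3/\rho)\big),\qquad \tau:=-\log\varkappa=\epsilon_1\big(v^2+O(\rho^{-2})\big).
\end{equation}
The operator $\mathcal L=\frac12\partial_\eta(1-\eta^2)\partial_\eta$ satisfies $\mathcal LP_n=-\frac12n(n+1)P_n$. Proposition \ref{prop:legendre} thus allows us to replace any polynomial $f(\eta)$ by $(e^{\tau\mathcal L}f)(1)$ under the expectation. From
\[
\mathcal L(1-\eta)^n=n^2(1-\eta)^{n-1}-\tfrac12n(n+1)(1-\eta)^n
\]
we see that for $f=(1-\eta)^n$ this value is $n!\,\tau^n+O(|\tau|^{n+1})$. We divide by $\epsilon_1^n$ and use \eqref{expand} and $|\psi|\le CL$. The result is
\[
\E\big[1_\GG\,\zeta\,(|\psi(x,t)|^{2n}-n!\,v^{2n})\big]=O(L^{2n+1}/\rho)+\tO(h^{1/100})\longrightarrow0 .
\]
For large $N$ the factor $1_\GG$ can be removed, by \eqref{bad} and the bound $|\psi|\le h^{-C}$.

Since $M$ is arbitrary, the pairs $(\psi(x,t),\psi_0)$ are tight in $\C\times\HH$. Let $(\psi^*,\psi_0^*)$ be a limit in law along a sequence $h\to0$. The higher moments provide uniform integrability, and weights determine measures on $\HH$. Hence
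\[
\E\big[\,|\psi^*|^{2n}\,\big|\,\psi_0^*\big]=n!\,|\psi_0^*(x)|^{2n}.
\]
The exponential law is determined by its moments, so $|\psi^*|^2$ is conditionally exponential with mean $|\psi_0^*(x)|^2$.

To find the law of the argument we take $\nu=\nu_0$. By \eqref{ZR} at $\lambda_1$ and $\bar\lambda_1$, and by $\|R_t\|\le4$,
\[
Z_{\nu_0}\hat\psi=-\frac2{\nu_0}\hat\psi+O(1),\qquad Z_{\nu_0}\overline{\hat\psi}=\frac2{\nu_0}\overline{\hat\psi}+O(1)
\]
on $\GG$, with absolute constants for small $h$. Let $\partial_{\arg}$ denote the angular derivative on $\C$. Proposition \ref{prop:inv} gives $|\E[\zeta(\psi_0^*)\,\partial_{\arg}f(\psi^*)]|\le C\nu_*$ for $f\in C_0^\infty(\C)$, where $C$ depends only on $f$ and $\zeta$. As $\nu_*>0$ is arbitrary, the conditional law of $\psi^*$ is rotation invariant. It is therefore the law of $|\psi_0^*(x)|\,\mathcal N$.

This holds for every limit point, which proves \eqref{law}. Uniform integrability then gives \eqref{moments} for continuous $\zeta$, and (i) and (ii) are special cases of \eqref{law}.
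\end{proof}

\section{Structure of the symmetries}\label{sec:structure}

It remains to prove Theorems \ref{thm:div} and \ref{thm:alg}. The two proofs are independent of each other.

\subsection{The divergence}\label{sub:div}

All quantities in this subsection are taken at time zero, and $z$ is again a space variable. A vector field of size one that depends on $\psi_0$ at distances of order $h$ generally has divergence of order $h^{-1/2}$. We shall gain almost a full power of $h$ from a reflection symmetry.

\begin{proof}[Proof of Theorem \ref{thm:div}]
\emph{Step 1: local functionals.} Put $\ell=h\rho^2$ and $\|q\|_y=\sup_z|q(z)|e^{-|z-y|/\ell}$. Within distance $1/(2\rho)$ of $\pm\nu$, Lemma \ref{lem:green} gives $G(y,z)=\tO(e^{-|y-z|/(Ch\rho)})$. This holds on the convex set of potentials considered there, which is invariant under translations and reflections.

Let $\FF(y)$ be $R(y,\pm\nu)-\sigma_3$ or $(R'R)(y,\pm\nu)$. This functional of $\psi_0$ commutes with translations and vanishes at $\psi_0=0$. Let $\mathsf F(y,z)$ be the kernel of $D\FF$. By \eqref{DR}, for each $j\ge0$,
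\begin{equation}\label{local}
\begin{aligned}
D^j\FF(y)[q_1,\dots,q_j]&=\tO\big(\textstyle\prod_k\|q_k\|_y\big),\\
D^j\mathsf F(y,z)[q_1,\dots,q_j]&=\tO\big(h^{-1}e^{-3|y-z|/\ell}\textstyle\prod_k\|q_k\|_y\big).
\end{aligned}
\end{equation}

If $\iota$ is a reflection of $\R$ and $u$ solves \eqref{zs}, then $\sigma_3u\circ\iota$ solves it with $(\psi_0\circ\iota,-\lambda)$ in place of $(\psi_0,\lambda)$. Therefore
\begin{equation}\label{reflect}
R(y,-\nu;\psi_0)=\sigma_3R(\iota y,\nu;\psi_0\circ\iota)\sigma_3 .
\end{equation}
Let $\iota_y$ be the reflection about $y$, and put $\OO(y)=R(y,\nu;\psi_0)-R(y,\nu;\psi_0\circ\iota_y)$. Then $X_\nu+X_{-\nu}=J\OO$ and $R_{11}(\nu)-R_{11}(-\nu)=\OO_{11}$. The functional $\OO$ satisfies \eqref{local}. Interpolating between $\psi_0$ and $\psi_0\circ\iota_y$, we also find
\begin{equation}\label{odd}
D^j\OO(y)[q_1,\dots,q_j]=\tO\Big(h\prod_k\|q_k\|_y+\sum_l\|q_l-q_l\circ\iota_y\|_y\prod_{k\ne l}\|q_k\|_y\Big).
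\end{equation}

By \eqref{ode},
\begin{multline*}
h(\widetilde Y_\nu+\widetilde Y_{-\nu})=-i\Big(\int_x^yR_{11}(\nu)\Big)J\OO+i\Big(\int_x^y\OO_{11}\Big)JR(-\nu)\\
+\frac h2J\big((R'R)(\nu)+(R'R)(-\nu)\big).
\end{multline*}
Say that a function of $\psi_0$ is \emph{smoothly} $\tO(\beta)$ if it is $\tO(\beta)$ on $\BB$ together with each derivative in $\HH$. By \eqref{odd}, $\OO(y)$ is smoothly $\tO(h)$, and so is $D\OO(y)[e]$ for a constant $e$. Thus $\zeta\chi(y/\rho)Z_\nu$ is a finite sum of terms $b(y)J\FF(y)$, where $b$ is scalar and supported in $|y|\le2\rho$. They are of two types:
\begin{itemize}
\item[$1^\circ$.] $\FF=\OO$, and $b$ and $\partial b$ are smoothly $\tO(1)$;
\item[$2^\circ$.] $b$ contains the factor $h$ or $\int_x^y\OO_{11}$, and is smoothly $\tO(h)$.
\end{itemize}
We treat one such term, and put $\mathbf u=\ve^{-1}\KK^{-1}(bJ\FF)$.

\emph{Step 2: separating the white noise.} We have $\KK^{-1}=w^{-1}(\partial^s+\sum_{k<s}w_k\partial^k)$, where the $w_k$ are bounded with all their derivatives. Hence $\partial^s\psi_0=\ve w\xi+q_*$, with $q_*=w\KK^{-1}V-\sum_{k<s}w_k\partial^k\psi_0$. Translation covariance gives $\partial\FF=D\FF[\partial\psi_0]$. Differentiating this repeatedly, we obtain
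\begin{equation}\label{split}
\mathbf u(y)=\int\mathsf A(y,z)\xi(z)\,dz+\mathbf r(y),\qquad \mathsf A(y,z)=b(y)\frac{w(z)}{w(y)}J\mathsf F(y,z).
\end{equation}
The integral is defined pathwise, because $\mathsf A(y,\cdot)$ is piecewise $C^1$ and decays exponentially. The identity follows by mollification.

Up to bounded deterministic factors, $\mathbf r$ is a sum of terms
\[
\ve^{-1}w^{-1}\,\partial^lb\;JD^j\FF[q_1,\dots,q_j],\qquad l\le s,
\]
where each $q_k$ is $q_*$ or a derivative of $\psi_0$ of order less than $s$. Writing $\FF=\int_0^1D\FF|_{\tau\psi_0}[\psi_0]\,d\tau$, we may assume $j\ge1$. For $|y|\le2\rho$ these arguments satisfy
\[
\|q_k\|_y=\tO(\mathsf Mw(y)),\qquad\|q_k-q_k\circ\iota_y\|_y=\tO(\mathsf Mh^\vartheta w(y)).
\]
The same bounds hold for the derivatives of $\KK f$ of order less than $s$, with $\|f\|_{\mathfrak H}$ in place of $\mathsf M$, since $H^s\subset C^{s-1/2}$. The factor $\partial^lb$ also involves fewer than $s$ derivatives of $\psi_0$. We apply \eqref{odd} to $\FF$ in type $1^\circ$. In type $2^\circ$ we apply it to $b$, unless $b$ already contains the factor $h$. In all cases
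\[
\mathbf r(y)=\tO(\ve^{-1}\mathsf M^Ch^\vartheta),\qquad D\mathbf r(y)[\KK f]=\tO(\ve^{-1}\mathsf M^Ch^\vartheta\|f\|_{\mathfrak H}).
\]
By \S\ref{sub:ibp}, $\|\mathbf r\|_{1,2}=\tO(\ve^{-1}h^\vartheta)$.

\emph{Step 3: the trace term.} The kernel of $\KK$ is $k(y,z)=w(y)(y-z)_+^{s-1}e^{z-y}/(s-1)!$. Since $s\ge4$, the map $z\mapsto k(\cdot,z)$ is bounded and Lipschitz with values in $\HH$. The pathwise integral in \eqref{split} equals the Skorokhod integral $\delta(\mathsf A(y,\cdot))$ plus
\[
\mathbf t(y)=\ve\sum_e\int\big(D\mathsf A(y,z)[k(\cdot,z)e]\big)e\,dz,
\]
where $e$ runs over a real orthonormal basis of $\C$. This is the usual relation between Stratonovich and Skorokhod integrals \cite[\S3.1]{Nu}, and it follows by mollifying $\xi$.

By \eqref{local}, replacing $k(\cdot,z)$ by $k(\cdot,y)$ and $w(z)/w(y)$ by $1$ produces an error that is smoothly $\tO(h)$. What remains is $\ve\sum_eD(bJD\FF[e])[k(\cdot,y)e]$. By Step 1 this is smoothly $\tO(h)$ for both types. Hence $\|\mathbf t\|_{1,2}=\tO(h)$.

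\emph{Step 4: the symmetric part.} We have shown that $\delta(\mathbf u)=\delta^2(\mathsf A)+\delta(\mathbf t+\mathbf r)$. Second derivatives are symmetric, so $\delta^2(\mathsf A)$ depends only on $\mathsf A(y,z)+\mathsf A(z,y)^{\mathsf T}$. The transpose refers to the bilinear form $-\langle\cdot,\cdot\rangle$ on the two-dimensional space of off-diagonal matrices, which is the complexification of the inner product of $\C$. We claim that, smoothly,
\begin{equation}\label{sym}
\mathsf A(y,z)+\mathsf A(z,y)^{\mathsf T}=\tO(e^{-|y-z|/\ell}).
\end{equation}

For type $2^\circ$ this follows from \eqref{local}. For type $1^\circ$, let $\mathsf S_\nu(y,z)$ be the off-diagonal part of the kernel of $DR(\nu)$, and let $\mathsf S=\mathsf S_\nu+\mathsf S_{-\nu}$, so that $J\mathsf F=J\mathsf S$. By \eqref{DR} and the cyclicity of the trace, $\mathsf S_{\pm\nu}(z,y)^{\mathsf T}=\mathsf S_{\pm\nu}(y,z)$. Also $J^{\mathsf T}=-J$. Since $b$ and $\log w$ are Lipschitz, it is enough to prove the bound \eqref{sym} for $[J,\mathsf S(y,z)]$.

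Let $\iota$ be the reflection that exchanges $y$ and $z$. By \eqref{reflect},
\[
\mathsf S_{-\nu}(y,z;\psi_0)=-\mathsf S_\nu(y,z;\psi_0\circ\iota)^{\mathsf T}.
\]
In dimension two, a matrix differs from its transpose by a multiple of $J$. Therefore
\[
[J,\mathsf S(y,z)]=\big[J,\ \mathsf S_\nu(y,z;\psi_0)-\mathsf S_\nu(y,z;\psi_0\circ\iota)\big].
\]
Now \eqref{sym} follows from \eqref{local}, because $\|q-q\circ\iota\|_y=\tO((h+|y-z|)\|q\|_\HH)$.

The kernel in \eqref{sym} vanishes unless $|y|\le2\rho$ or $|z|\le2\rho$. Since $\KK:\mathfrak H\to\HH$ is Hilbert-Schmidt, its $\|\cdot\|_{2,2}$ norm is $\tO(h^{1/2})$. Meyer's inequality completes the proof.
\end{proof}

\subsection{The determinant}\label{sub:alg}

We return to the notation of \S\ref{sub:moments}. Let $\mathfrak g=\mathfrak{sl}_2(\C)$ and $\mathfrak n_\pm=z^{\pm1}\mathfrak g[z^{\pm1}]$. We use the following case of the theorem of Garland and Lepowsky \cite{GL}: \emph{the Lie algebra homology $H_n(\mathfrak n_-,\C)$ is the irreducible $\mathfrak g$-module of dimension $2n+1$, and it is concentrated in degree $-n(n+1)/2$ with respect to $z$.}

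\begin{proof}[Proof of Theorem \ref{thm:alg}]
The algebra $\mathfrak n_-$ acts on $\mathfrak n_+\simeq\mathfrak g[z,z^{-1}]/\mathfrak g[z^{-1}]$ by $\mathsf a\cdot\mathsf b=[\mathsf a,\mathsf b]_{>0}$, where the subscript selects the positive powers of $z$. The pairing $\gamma(\mathsf a,\mathsf b)=\Res_{z=0}\langle\mathsf a,d\mathsf b\rangle$ satisfies $\gamma(\mathsf a_j,\mathsf b_k)=\gamma_{jk}$ and the Kac-Moody cocycle identity
\begin{equation}\label{cocycle}
\gamma([\mathsf a,\tilde{\mathsf a}],\mathsf b)=\gamma(\mathsf a,\tilde{\mathsf a}\cdot\mathsf b)-\gamma(\tilde{\mathsf a},\mathsf a\cdot\mathsf b).
\end{equation}
We have $\nabla_j\mathsf a_l=[\mathsf a_j,z^{-l}R_t]_{<0}$ and $\nabla_j\mathsf b_k=[\mathsf a_j,z^kR_t]_{>0}$. Taking the principal part of the identity $[z^{-j}R_t,z^{-l}R_t]=0$, we get
\begin{equation}\label{flat}
\nabla_j\mathsf a_l-\nabla_l\mathsf a_j=[\mathsf a_j,\mathsf a_l],\qquad\nabla_j\mathsf b_k=\mathsf a_j\cdot\mathsf b_k .
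\end{equation}
Together with \eqref{cocycle}, this proves the first assertion.

Let $\mathcal C^k$ be the space of $\mathfrak g$-invariant linear forms on $\Lambda^k\mathfrak n_-\otimes\Lambda^n\mathfrak n_+$ that vanish outside total degree zero. These spaces form a subcomplex of the Chevalley-Eilenberg complex of $\mathfrak n_-$ with coefficients in $(\Lambda^n\mathfrak n_+)^*$. We call the degree in $\Lambda^n\mathfrak n_+$ the \emph{level}. The differential is $\mathrm d=\mathrm d_0+\mathrm d_1$. The part $\mathrm d_0$ comes from the bracket of $\mathfrak n_-$ and preserves the level. The part $\mathrm d_1$ comes from the action on $\mathfrak n_+$ and raises it.

Write $\mathsf a=\mathsf a_1\wedge\dots\wedge\mathsf a_n$ and $\mathsf b=\mathsf b_1\wedge\dots\wedge\mathsf b_n$. By \eqref{flat}, for $\varphi\in\mathcal C^{n-1}$,
\begin{equation}\label{exact}
(\mathrm d\varphi)(\mathsf a\otimes\mathsf b)=\sum_{j=1}^n(-1)^j\nabla_j\,\varphi(\mathsf a_1\wedge\dots\widehat{\mathsf a_j}\dots\wedge\mathsf a_n\otimes\mathsf b),
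\end{equation}
where the hat indicates omission. By \eqref{cocycle}, $\gamma$ is a cocycle with values in $\mathfrak n_+^*$. Its $n$th exterior power, the form $\det\gamma\in\mathcal C^n$, is therefore closed.

Put $n_*=n(n+1)/2$. By the theorem of Garland and Lepowsky and the complete reducibility of $\mathfrak g$-modules, every $\mathrm d_0$-closed element of $\mathcal C^n$ of a level different from $n_*$ is $\mathrm d_0$-exact. The component of lowest level of a closed form is $\mathrm d_0$-closed. Removing such components one at a time, we can write
\[
\det\gamma=\mathrm d\varphi+\varphi_*,
\]
where $\varphi_*$ is closed and has no components of level below $n_*$. By \eqref{exact}, the first term contributes a sum $\sum_j\nabla_jF_j$ of the required kind.

The element $\mathsf b$ has no components of degree above $n_*$. Hence $\varphi_*(\mathsf a\otimes\mathsf b)$ equals
\[
\mathcal P(r_0,\tilde r_0):=\varphi_*\big(r_0z^{-1}\wedge\dots\wedge r_0z^{-n}\otimes\tilde r_0z\wedge\dots\wedge\tilde r_0z^n\big).
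\]
The first wedge product is a cycle, and the component of $\varphi_*$ of level $n_*$ is $\mathrm d_0$-closed. Thus $\mathcal P$ depends only on the class of this cycle in $H_n(\mathfrak n_-,\C)$. That class is an equivariant polynomial in $r_0$, homogeneous of degree $n$, with values in the irreducible module of dimension $2n+1$. Its components are therefore harmonic polynomials on $\mathfrak g\simeq\C^3$.

So $\mathcal P$ is harmonic of degree $n$ in $r_0$ and invariant under simultaneous rotations of $r_0$ and $\tilde r_0$. On unit vectors it is consequently a constant multiple of the zonal harmonic $P_n(\langle r_0,\tilde r_0\rangle)$. To find the constant, take $r_0=\tilde r_0=\sigma_3$ and all other coefficients zero. All the $\nabla_j$ vanish at this point, and $\gamma_{jk}=j\delta_{jk}$. The constant is therefore $n!$.
\end{proof}

\end{document}
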